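\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Bbf}{\mathbf B}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimM}{\overline{\dim}_M}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}

\title[Large singular sets of area minimizing currents]{Area minimizing currents whose singular set has infinite $(m-2)$-measure and Minkowski dimension above $m-2$}
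\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $m\geq3$ and every codimension at least $3$, we construct a calibrated $m$-dimensional integral current in a smooth Riemannian manifold whose singular set, in each neighbourhood of some interior point, has infinite $\Hcal^{m-2}$-measure and upper Minkowski dimension at least $m-\frac32$. This answers in the negative, for smooth metrics, the question of whether the singular set has locally finite $\Hcal^{m-2}$-measure. It also shows that the density hypothesis in Skorobogatova's Minkowski bound is sharp.
\end{abstract}

\maketitle

\noindent{\footnotesize\textbf{\textit{Key words---}} area minimizing currents, singular set, Minkowski dimension, calibrations, Lawlor necks, unique continuation}

\section{Introduction and Main Results}

The oriented Plateau problem can be solved among integral currents in every dimension and codimension, but the solutions may be singular. This article is about how large the singular set can be. The regularity theory is usually developed in the following setting.

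\begin{assumption}\label{asm}
$\Sigma\subset\R^{m+n}$ is an embedded submanifold of class $C^{3,\eps_0}$ and dimension $m+\bar n$, where $\bar n\geq2$, and $T$ is an $m$-dimensional integral current which minimizes area in $\Sigma$.
\end{assumption}

We write $\Sing T$ for the set of points of $\spt T\setminus\spt\partial T$ near which $\spt T$ is not a $C^{1,\alpha}$ submanifold. Its subsets $\Sing_QT$ and $\Sing_{\geq Q}T$ consist of the points where the density $\Theta(T,\cdot)$ equals $Q$, respectively is at least $Q$. A singular point is \emph{flat} if one of its tangent cones is supported in a plane, and $\mathfrak F_Q(T)$ is the set of flat points of $\Sing_QT$.

Almgren \cite{Alm} proved that $\Sing T$ has Hausdorff dimension at most $m-2$; see De Lellis \& Spadaro \cite{DS} for the statement under Assumption \ref{asm}. If $m=2$, the singular points are isolated, by Chang \cite{Ch} and De Lellis, Spadaro \& Spolaor \cite{DSS}. For area minimizing hypersurfaces, Naber \& Valtorta \cite{NV} showed that the whole singular set has locally finite measure and Minkowski content in the critical dimension, which there is $m-7$.

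In higher codimension, Skorobogatova \cite[Theorem 1.2]{Sk} proved that for every positive integer $Q$,
\begin{equation}\label{eq:Sk}
\dimM(\Sing_{\geq Q}T\cap\overline\Omega)\leq m-2\qquad\text{if }\ \Omega\Subset\R^{m+n}\setminus(\spt\partial T\cup\Sing_{\geq Q+1}T),
\end{equation}
where $\dimM$ is the upper Minkowski dimension. The singular set was then shown to be countably $(m-2)$-rectifiable by De Lellis, Minter \& Skorobogatova \cite{DSk,DMS} and, independently, by Krummel \& Wickramasekera \cite{KW}. In Euclidean space, the latter authors split it locally into finitely many locally compact sets, each of which has finite $\Hcal^{m-2}$-measure near each of its own points. Caldini \& Skorobogatova \cite{CS} proved that $\mathfrak F_Q(T)$ has finite $\Hcal^{m-2}$-measure near any flat point of density $Q$.

None of these estimates controls singular points that accumulate at a point of higher density. One would like to remove the restriction on $\Omega$ in \eqref{eq:Sk}, and ultimately to know that all of $\Sing T$ has locally finite $(m-2)$-dimensional measure and Minkowski content. The finiteness of the measure is recorded as an open problem in \cite[Section 1.1]{CS}. We show that all of these statements are false.

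\begin{theorem}\label{thm:main}
Let $m\geq3$, $\bar n\geq3$ and $Q\geq2$ be integers. There are a $C^\infty$ metric $g$ on $\R^{m+\bar n}$, a $C^\infty$ calibration for $g$, and a calibrated $m$-dimensional integral current $T$ with $0\in\spt T\setminus\spt\partial T$, such that:
\begin{enumerate}[(i)]
\item the singular points on a certain $(m-3)$-plane through $0$ have density $Q+1$, and all other singular points have density $Q$;
\item if $E$ is either $\mathfrak F_Q(T)$ or $\Sing_QT\setminus\mathfrak F_Q(T)$, then for every neighbourhood $U$ of $0$,
\[
\Hcal^{m-2}(E\cap U)=\infty\qquad\text{and}\qquad\dimM(E\cap U)\geq m-\tfrac32 .
\]
\end{enumerate}
The metric agrees with the Euclidean one to infinite order at $0$, and can be taken arbitrarily close to it in any given $C^l$ norm.
\end{theorem}

By Nash's theorem, $(\R^{m+\bar n},g)$ is isometric to a smooth submanifold $\Sigma$ of a Euclidean space. Since calibrated currents minimize area, we obtain:

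\begin{corollary}
Under Assumption \ref{asm}, even with $\Sigma$ of class $C^\infty$, the set $\Sing T$ need not have locally finite $\Hcal^{m-2}$-measure, and its compact subsets may have upper Minkowski dimension larger than $m-2$. For every $Q\geq2$, the estimate \eqref{eq:Sk} fails in general once $\Omega$ is allowed to contain a point of density $Q+1$.
\end{corollary}

The hypothesis $m\geq3$ is necessary, by \cite{Ch,DSS}. Our construction leaves open the case $\bar n=2$ and the case of real analytic metrics, including the Euclidean one. We do not claim that the exponent $m-\frac32$ is the largest possible.

Smooth perturbations of the metric were used to produce fractal singular sets by Simon \cite{Si} and Liu \cite{Liu1}. Those sets lie in smooth submanifolds of dimension at most $m-2$. Our way of calibrating, by pulling back the special Lagrangian structure through a varying element of $GL(6,\R)$, comes from Liu \cite{Liu2}, who credits ideas of De Lellis and Bryant. We need a version for two sheets that are extremely close and cross many times. The necks are those of Lawlor \cite{La}. Building a rapidly decaying solution shell by shell is a classical device in counterexamples to unique continuation, as in \cite{Pl,Me}. The new point is that necks leading to a third sheet act as point charges for the difference of the first two, and that these charges can be prescribed almost freely near a line.

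\section{Notation}

We use the following notation throughout.
\begin{align*}
&z=x+i\xi&&\text{a point of $\C^3$; we write $x=(x',x_3)$ and call $x_3$ the \emph{height};}\\
&\pi_0&&\text{the plane $\{\xi=0\}$, identified with $\R^3$;}\\
&B_r(p),\ \Bbf_r(p)&&\text{open balls in $\R^3$ and in $\C^3$, centered at $0$ if $p$ is omitted;}\\
&g_0,\ \phi_0&&\text{the Euclidean metric and the form $\mathrm{Re}(dz_1\wedge dz_2\wedge dz_3)$;}\\
&\chi(v)&&\text{a smooth function of $|v|$ with values in $[0,1]$,}\\
&&&\text{equal to $1$ for $|v|\leq1$ and to $0$ for $|v|\geq2$;}\\
&u^*(x)&&\text{the Kelvin transform $|x|^{-1}u(x/|x|^2)$;}\\
&\theta(x)&&\text{the weight $\exp(-\log^2|x|)$, with $\theta(0)=0$.}
\end{align*}
Matrices carry the Hilbert--Schmidt norm. The constants $c,C>0$ are absolute unless a subscript shows a dependence. A submanifold is called calibrated by $\phi$ if each tangent plane is calibrated for one of its two orientations, and we then give it that orientation. By \cite{HL}, $\phi_0$ has comass one, and the graph $\{\xi=Sx\}$ of a real $3\times 3$ matrix $S$ is special Lagrangian, that is, calibrated by $\phi_0$, exactly when
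\[
\Ecal_0(S):=(\tr S-\det S,\ S-S^{T})=0 .
\]

\begin{definition}
A smooth function $u$ on a subset of $B_{1/2}\setminus\{0\}$ is \emph{negligible} if $|D^lu|\leq C_{l,q}\theta^q$ for all $l,q\geq0$. It is \emph{moderate} if for each $l$ there is $q$ with $|D^lu|\leq C_l\theta^{-q}$. For functions given on infinitely many balls or annuli, the constants must be the same on all of them. We use the same words for functions of $(x,\xi)$ with $|\xi|\leq1$, the weight still being $\theta(x)$.
\end{definition}

The product of a negligible and a moderate function is negligible. If $\Phi$ is smooth with $\Phi(0)=0$ and $u$ is negligible, then $\Phi(u)$ is negligible near the origin. A negligible function on a punctured ball extends smoothly, and vanishes to infinite order at $x=0$.

\section{Key preliminary results}\label{s:prelim}

We state four lemmas here and prove them in Section \ref{s:proofs}. A \emph{multipole of order at most $d$} is a harmonic function on $\R^3\setminus\{0\}$ which tends to $0$ at infinity and is $O(|x|^{-d-1})$ at $0$. The first lemma replaces multipoles by point charges in a thin box.

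\begin{lemma}\label{lem:charges}
Let $0<\tau\leq\sigma\leq1$, let $J$ be an odd positive integer, and let $U_1,U_2$ be multipoles of orders at most $d_1,d_2<J$. Suppose that $b>0$ and
\[
b\geq400\sum_{i=1}^2(d_i+1)(J^2/\tau)^{d_i}\max_{\partial B_1}|U_i| .
\]
Then there are a finite set $X\subset[-\tau,\tau]^2\times[-\sigma,\sigma]$ and numbers $c_p$, $p\in X$, with $b/4\leq|c_p|\leq b$, such that
\[
\Big|U_1(x)+U_2(x)-\sum_{p\in X}\frac{c_p}{|x-p|}\Big|\leq\frac{2^{1-J}\,b\,\#X}{|x|}\qquad\text{for }|x|\geq4\sigma .
\]
The heights of distinct points of $X$ differ by at least $\sigma/(12^3J^8)$. In order of increasing height, the signs of the $c_p$ are $+,-,\dots,+,-$.
\end{lemma}

The second lemma solves an equation to infinite order along a plane.

\begin{lemma}\label{lem:borel}
Let $V\subset\R^2$ be open and $f_0\in C^\infty(\R\times V)$. Let $\mathcal G(S)$ be either $\tr S$ or $\tr S-\det S$; in the second case assume $|D^2f_0|\leq\frac12$ on $\{y_1=0\}$. There is $f\in C^\infty(\R\times V)$ such that $f-f_0$ and $\nabla(f-f_0)$ vanish on $\{y_1=0\}$, and $\mathcal G(D^2f)$ vanishes there to infinite order. Moreover, $f=f_0$ on $\R\times V'$ whenever $V'\subset V$ is open and $\mathcal G(D^2f_0)=0$ near $\{0\}\times V'$.
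\end{lemma}

Next we describe the necks. For small $\alpha$, consider the special Lagrangian plane
\[
\Pi_\alpha:=\{x'=\tan(\alpha/2)\,\xi',\ \ \xi_3=\tan(\alpha)\,x_3\}.
\]
It meets $\pi_0$ in the vertical axis if $\alpha=0$, and only at the origin otherwise.

\begin{lemma}\label{lem:neck}
For small $\kappa>0$ there is $\alpha(\kappa)\in[c\kappa,C\sqrt\kappa]$ with the following property. Given $c_0\neq0$, set $\delta=(3|c_0|/\kappa)^{1/3}$ and $\alpha=-\mathrm{sign}(c_0)\,\alpha(\kappa)$. There is a properly embedded special Lagrangian $\Ncal(\kappa,c_0)\subset\C^3$ which is the union of a subset of $\Bbf_{2C\delta}$ and two normal graphs, over $\pi_0\setminus\Bbf_{C\delta}$ and $\Pi_\alpha\setminus\Bbf_{C\delta}$. Both graphing functions $n$ satisfy $|D^ln(x)|\leq C_l|c_0||x|^{-2-l}$, and the one over $\pi_0$ satisfies
\[
\big|D^l\big(n-c_0\nabla|x|^{-1}\big)\big|\leq C_l|c_0|\,\delta^2|x|^{-4-l}.
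\]
\end{lemma}

The last lemma is the linear algebra behind the calibration. Here $\phi\in\Lambda^3(\R^6)^*$ is close to $\phi_0$, while $K\in\mathfrak{so}(3)$ and $S\in\R^{3\times3}$ are small. We write $d\xi_{123}=d\xi_1\wedge d\xi_2\wedge d\xi_3$.

\begin{lemma}\label{lem:alg}
There are an inner product $g(\phi,K)$ on $\R^6$ and a vector $\Ecal(\phi,K,S)\in\R\times\mathfrak{so}(3)$, both smooth in their arguments, such that:
\begin{enumerate}[(a)]
\item $(\phi,g(\phi,K))$ is the pull-back of $(\phi_0,g_0)$ by a linear isomorphism;
\item if $\Ecal(\phi,K,S)=0$, then $\phi$ calibrates the graph of $S$ with respect to $g(\phi,K)$;
\item $g(\phi_0,0)=g_0$ and $\Ecal(\phi_0,0,S)=\Ecal_0(S)$;
\item the map $(s,K)\mapsto\Ecal(\phi_0+s\,d\xi_{123},K,0)$ has invertible differential at $(0,0)$.
\end{enumerate}
\end{lemma}

\section{Reduction to three dimensions}

Theorem \ref{thm:main} follows from the next statement.

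\begin{theorem}\label{thm:3d}
There are a smooth closed $3$-form $\phi$ and a smooth metric $g$ on $\C^3$ such that $(\phi,g)$ is at each point a linear pull-back of $(\phi_0,g_0)$, and $g-g_0$ is compactly supported, vanishes to infinite order at $0$, and is as small as desired in a given $C^l$ norm. For some $r>0$ there are also calibrated, properly embedded submanifolds $L\subset\Bbf_r$ and $M\subset\Bbf_r\setminus\{0\}$, with $0\in L$, such that:
\begin{enumerate}[(a)]
\item $M$ has density $2$ at the origin.
\item There are $R_k\downarrow0$ and $\nu_k=R_k^{-1+o(1)}$ such that, for large $k$, the set $L\cap M\cap\Bbf_{R_k}$ contains at least $c\nu_k^3$ segments of length $\lambda_k=R_k/\nu_k$ whose midpoints are at least $2\lambda_k$ apart.
\item $L$ and $M$ do not coincide near any point of these segments. They are tangent at all such points if $k$ is even, and at none if $k$ is odd.
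\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T_0=(Q-1)\llbracket L\rrbracket+\llbracket M\rrbracket$. In $\Bbf_r$ its boundary is supported at $0$. For a smooth $2$-form $\omega$ and small $s$, (a) gives
\[
|\partial T_0(\omega)|=\big|T_0\big(d(\chi(z/s)\omega)\big)\big|\leq C_{\omega,Q}\,s^2,
\]
so this boundary vanishes. Restrict $T_0$ to a smaller ball, chosen so that the restriction has a boundary of finite mass. We obtain a calibrated integral current.

Its singular points other than $0$ lie in $L\cap M$ and have density $Q$, and its density at $0$ is $Q+1$. If $L\cup M$ is a submanifold near a point of $L\cap M$, then $L$ and $M$ coincide near that point. So by (c) the segments consist of singular points, which are flat for even $k$ and not flat for odd $k$. In particular $0$ is singular. The segments of generation $k$ have total length at least
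\[
c\nu_k^3\lambda_k=c\nu_k^2R_k=R_k^{-1+o(1)}\longrightarrow\infty .
\]
Covering them takes at least $c\nu_k^3=\lambda_k^{-3/2+o(1)}$ balls of radius $\lambda_k$. This proves the theorem for $m=\bar n=3$.

In general, give $\C^3\times\R^{m-3}\times\R^{\bar n-3}$ the product metric and let
\[
T=T_0\times\llbracket[-1,1]^{m-3}\rrbracket\times\llbracket0\rrbracket .
\]
The form $\phi\wedge dx_4\wedge\dots\wedge dx_m$ is closed. It has comass one, because $\phi_0\wedge dx_4\wedge\dots\wedge dx_m$ is the restriction of $\mathrm{Re}(dz_1\wedge\dots\wedge dz_m)$ to $\C^3\times\R^{m-3}$. Hence it calibrates $T$. Finally, (i) and (ii) follow by taking products.
\end{proof}

\section{Overview of the remaining argument}

The submanifold $L$ will be very close to $\pi_0$. The submanifold $M$ will consist of a second sheet close to $\pi_0$ and a sheet close to $\Pi_0$, joined by infinitely many necks. To first order, the two sheets near $\pi_0$ differ by $\nabla h$ with $h$ harmonic, and they meet where $\nabla h=0$. For a function harmonic in a whole ball, unique continuation limits the size of this set. By Lemma \ref{lem:neck}, however, each neck gives $h$ a pole. We proceed in three steps.
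\begin{enumerate}[Step 1.]
\item Using poles near the vertical axis, we build an almost harmonic $h$ which vanishes to infinite order at $0$ and oscillates with wavelength about $R_k^2$ at scale $R_k$ (Section \ref{s:linear}).
\item We bend $\Pi_0$ so that it crosses $\pi_0$ at the poles, and insert a neck at each of them (Section \ref{s:sheets}).
\item We absorb all errors in a smooth change of the form and the metric (Section \ref{s:cal}). No change is made on the necks, where the curvature is large.
\end{enumerate}

\section{The linear model}\label{s:linear}

\subsection{Parameters}
Fix a large number $\ell_0$, let $\ell_{k+1}=\ell_k^4$, and set
\begin{gather*}
R_k=e^{-\ell_k},\qquad G_k=e^{\ell_k^{3/4}},\qquad\tau_k=e^{-\ell_k^{5/4}},\qquad\eps_k=e^{-\ell_k^{5/2}},\\
N_k=\Big\lfloor\frac1{100R_kG_k}\Big\rfloor,\quad\nu_k=\Big\lfloor\frac{N_k}{G_k}\Big\rfloor,\quad\lambda_k=\frac{R_k}{\nu_k},\quad a_k=e^{-N_k},\quad b_k=a_{k-1}^{1/2}.
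\end{gather*}
All inequalities between these numbers are understood for $\ell_0$ large. Both $N_k$ and $\nu_k$ are $R_k^{-1+o(1)}$, and
\begin{equation}\label{eq:par}
R_k^2\leq\lambda_k\ll R_k\ll G_k^{-1}=e^{-\ell_{k-1}^3}\ll\lambda_{k-1},\qquad\nu_k\ell_{k+1}^2=o(N_k).
\end{equation}
The weight satisfies
\begin{equation}\label{eq:weight}
\theta(x)\geq e^{-5\ell_k^2}\ \text{ if }\ \lambda_k/2\leq|x|\leq1,\qquad\theta(x)\leq\tau_k^3\ \text{ if }\ |x|\leq3/G_k .
\end{equation}
Thus, on the shells $R_k\leq|x|\leq3/G_k$, the constants $b_k$ are negligible and the constants $\tau_k^{-1}$, $R_k^{-1}$ are moderate.

\begin{proposition}\label{prop:h}
There are finite sets $X_k\subset\R^3$, $k\geq1$, numbers $c_p$ for $p\in X:=\bigcup_kX_k$, and a smooth function $h$ on $B_{\lambda_0}\setminus(X\cup\{0\})$, with the following properties.
\begin{enumerate}[(a)]
\item If $p\in X_k$, then $|p'|\leq2\tau_k$, $50R_k\leq|p_3|\leq2/G_k$ and $b_k/4\leq|c_p|\leq b_k$. Distinct points of $X_k$ have heights at least $R_k^{12}$ apart. In each of the sets $X_k\cap\{\pm x_3>0\}$, ordered by increasing height, the signs of the $c_p$ are $+,-,\dots,+,-$.
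\item If $p\in X_k$, then $h=c_p|x-p|^{-1}+h_p$ on $B_{4\tau_k}(p)$, where $h_p$ is harmonic and $|h_p|\leq b_kR_k^{-25}$.
\item $h$ is negligible on the set $\Dcal$ obtained from $B_{\lambda_0}\setminus\{0\}$ by removing all the balls $\overline B_{\tau_k/2}(p)$, $p\in X_k$.
\item The matrix field $Z=\Delta h\,D^2h/|D^2h|^2$, defined to be $0$ where $D^2h=0$, is smooth and negligible on $\Dcal$.
\item For each $k\geq1$, $\nabla h$ vanishes on at least $c\nu_k^3$ vertical segments of length $\lambda_k$ in $B_{R_k}\setminus B_{2\lambda_k}$, whose midpoints are at least $2\lambda_k$ apart. It does not vanish identically near any of their points. On these segments $D^2h$ vanishes everywhere if $k$ is even, and nowhere if $k$ is odd.
\end{enumerate}
\end{proposition}

The rest of this section proves Proposition \ref{prop:h}.

\subsection{The oscillating patterns}\label{ss:pattern}
For odd $k$, let
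\[
W_k(y)=\widetilde W_k(y)=e^{y_3}(\cos y_1-\cos y_2).
\]
This function is harmonic, its gradient vanishes on $2\pi\Z^2\times\R$, and $(\partial_{11}W_k)^2+(\partial_{13}W_k)^2=e^{2y_3}$.

For even $k$, let $v_1,v_2,v_3\in\R^2\cong\C$ be the cube roots of unity, and define the harmonic functions
\[
W^s=e^{y_3}\sum_j\sin(v_j\cdot y'),\qquad W^c=e^{y_3}\sum_j\cos(v_j\cdot y'),\qquad W_k=W^s+\eps_kW^c .
\]
Let $\Gamma$ be the lattice of those $y'$ with $v_j\cdot y'\in2\pi\Z$ for all $j$. Its points are at least $4\pi/\sqrt3>7$ apart. If $D^2W^s=0$ at a point, the three sines vanish, since the matrices $v_j\otimes v_j$ are independent. The three cosines are then equal, since $\partial_3\nabla_{y'}W^s=0$. As $\sum v_j=0$, they equal $1$, and so $y'\in\Gamma$.

Put $\mathsf Hu=(\partial_{11}u-\partial_{22}u,\,2\partial_{12}u)$. From
\[
W^s=e^{y_3}\big(-\tfrac18\mathrm{Re}(y_1+iy_2)^3+O(|y'|^5)\big)
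\]
we get $|\mathsf HW^s|\geq ce^{y_3}|y'|$ for small $y'$. By periodicity, $|D^2W^s|\geq ce^{y_3}\operatorname{dist}(y',\Gamma)$ everywhere. Where $\operatorname{dist}(y',\Gamma)\leq C\eps_k$ we have $\partial_{33}W_k\geq\eps_ke^{y_3}$. Hence, for both parities of $k$,
\begin{equation}\label{eq:W}
|D^2W_k|\geq c\,\eps_ke^{y_3},\qquad|D^lW_k|\leq C_le^{y_3}.
\end{equation}

For even $k$ we now remove the term $\eps_kW^c$ near many points. Apply Lemma \ref{lem:borel} with $\mathcal G=\tr$ to $\chi W^c$, multiply the result by $\chi(2y_1)$, and average over the rotations by multiples of $2\pi/3$ about the vertical axis. This gives $Y\in C_c^\infty(B_3)$, invariant under those rotations, such that $Y=W^c$ on $B_{1/2}$ and $\Delta Y$ vanishes to infinite order on the axis. Set
\[
\widetilde W_k(y)=W_k(y)-\eps_k\sum_{o}e^{o_3}\,Y(y-o),
\]
where $o$ runs over the points of $\Gamma\times7\Z$ with $5\leq|o|\leq\nu_k-3$. The balls $B_3(o)$ are disjoint, and
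\[
e^{-o_3}\widetilde W_k(o+y)=W^s(y)+\eps_k(W^c-Y)(y)\qquad\text{for }y\in B_3 .
\]
By rotational invariance, $\mathsf H(W^c-Y)$ vanishes on the axis. So the Hessian of the right-hand side has norm at least $c|y'|$ on $B_3$, while its Laplacian is $-\eps_k\Delta Y$. Therefore
\begin{equation}\label{eq:Z}
\Delta\widetilde W_k\,D^2\widetilde W_k/|D^2\widetilde W_k|^2\ \text{ is smooth, with $C^l$ norm at most }C_l\eps_k .
\end{equation}
On $B_{1/2}(o)$ we have $\widetilde W_k=W^s$, whose gradient and Hessian vanish on the vertical diameter.

\subsection{Passing from one scale to the next}
Let $P_k$ be the Taylor polynomial of degree $d_k=30\nu_k$ of $a_kW_k(\cdot/\lambda_k)$ at $0$. It is harmonic. The part of $W_k$ of degree $d$ is bounded by $6|y|^d/d!$. Together with \eqref{eq:par}, this gives
\begin{equation}\label{eq:P}
\begin{gathered}
|P_k(x)|\leq6a_ke^{|x|/\lambda_k},\qquad|P_k|\leq17a_k\lambda_k^{-d_k}\leq a_k^{1/2}\ \text{ on }B_1,\\
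|P_k-a_kW_k(\cdot/\lambda_k)|\leq4a_ke^{-30\nu_k}\ \text{ on }B_{3R_k}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:step}
For $k\geq1$ there are $X_k$ and $c_p$ as in Proposition \ref{prop:h}(a) such that the function $H_k:=P_{k-1}+\sum_{p\in X_k}c_p|x-p|^{-1}$ satisfies
\begin{align}
|H_k-a_kW_k(\cdot/\lambda_k)|&\leq a_ke^{-29\nu_k}&&\text{for }|x|<3R_k,\label{eq:in}\\
|H_k-a_{k-1}W_{k-1}(\cdot/\lambda_{k-1})|&\leq a_{k-1}G_k^{-1/2}&&\text{for }\lambda_{k-1}/2\leq|x|\leq3\lambda_{k-1}.\label{eq:out}
\end{align}
\end{lemma}

\begin{proof}
Write $R,G,N$ for $R_k,G_k,N_k$. The functions $V_1=P_{k-1}^*$ and $V_2=-P_k^*$ are multipoles of orders at most $d_{k-1}$ and $d_k$. By \eqref{eq:par} and \eqref{eq:P},
\begin{equation}\label{eq:V}
|V_1(y)|\leq17a_{k-1}|y|^{-1},\quad|V_2(y)|\leq a_k^{1/2}|y|^{-1}\leq a_{k-1}|y|^{-1}\qquad\text{for }|y|\geq G/2 .
\end{equation}
Take a central difference of order $2N$ of $V=V_1+V_2$ in the vertical direction $e_3$:
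\[
F(y)=\sum_{|j|\leq N}\mathsf m_jV(y-jGe_3),\qquad\mathsf m_j=(-1)^j\binom{2N}{N+j}\Big/\binom{2N}N .
\]
Here $\mathsf m_0=1$ and $|\mathsf m_j|\leq1$. With $U_{j,i}=\mathsf m_j\big(V_i(\cdot-jGe_3)\big)^*$, define
\[
\widetilde H:=P_k+F^*=P_{k-1}+\sum_{0<|j|\leq N}(U_{j,1}+U_{j,2}).
\]

Let $|y|\geq1/(3R)\geq33NG$. A harmonic function bounded by $1$ on a ball of radius $\rho$ has partial derivatives of order $l$ at most $(3l/\rho)^l$ at the center \cite[Theorem 2.10]{GT}. Taking $\rho=|y|/2$ and using \eqref{eq:V}, we find
\[
|F(y)|\leq G^{2N}\sup_{|s|\leq NG}|\partial_3^{2N}V(y+se_3)|\leq\Big(\frac{12NG}{|y|}\Big)^{2N}\frac{54a_{k-1}}{|y|}\leq\frac{e^{-2N}}{|y|},
\]
because $12/33<1/e$. Hence
\begin{equation}\label{eq:in2}
|\widetilde H-P_k|\leq a_k^2\qquad\text{on }B_{3R}.
\end{equation}
If instead $|x|\geq\lambda_{k-1}/2$, then $x/|x|^2$ is at distance at least $|j|G/2$ from $jGe_3$. So \eqref{eq:V} gives
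\begin{equation}\label{eq:out2}
|\widetilde H(x)-P_{k-1}(x)|\leq\frac{Ca_{k-1}\log N}{\lambda_{k-1}G}\leq\tfrac12a_{k-1}G^{-1/2}.
\end{equation}

For $j\neq0$, the functions $U_{j,1}$ and $U_{j,2}$ have removable singularities at $0$. They are multipoles centered at $e_3/(jG)$, of orders at most $d_{k-1}$ and $d_k$. By \eqref{eq:V}, they are bounded by $a_{k-1}$ and $a_k^{1/2}$ respectively on the unit sphere about that point. We apply Lemma \ref{lem:charges} about each center, with $\tau=\tau_k$, $\sigma=R^3$, $b=b_k$ and an odd $J\in[1/R,2/R]$. This is allowed: since $\log(J^2/\tau_k)\leq\ell_k^2$, by \eqref{eq:par} the required lower bound for $b$ is at most
\[
e^{-(1-o(1))N_{k-1}}+e^{-(1/2-o(1))N_k}\leq b_k .
\]

Let $X_k$ be the union of the resulting sets. The centers are at least $1/(N^2G)\geq R^2$ apart, and their distances from $0$ lie in $[100R,1/G]$. This gives Proposition \ref{prop:h}(a), and in particular $\#X_k\leq R^{-12}$. At distance at least $4R^3$ from all the centers,
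\[
|H_k-\widetilde H|\leq2^{-J}R^{-15}\leq a_k^2 .
\]
Combining this with \eqref{eq:P}, \eqref{eq:in2} and \eqref{eq:out2} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:h}]
For $k\geq1$, set
\[
h=H_k\ \text{ on }\{2R_k\leq|x|\leq\lambda_{k-1}\},\qquad h=a_k\widetilde W_k(\cdot/\lambda_k)\ \text{ on }\{2\lambda_k\leq|x|\leq R_k\}.
\]
On the shells $\{R_k\leq|x|\leq2R_k\}$ and $\{\lambda_k\leq|x|\leq2\lambda_k\}$, interpolate between the two adjacent formulas using $\chi(x/R_k)$ and $\chi(x/\lambda_k)$ respectively.

We already have (a), and (b) follows from (a) and \eqref{eq:P}. Part (e) follows from Section \ref{ss:pattern}. For (c), note that $|H_k|\leq Cb_kR_k^{-12}\tau_k^{-1}$ at the points of $B_{3\lambda_{k-1}}$ at distance at least $\tau_k/4$ from $X_k$. By harmonicity, each derivative costs at most a further factor of order $\tau_k^{-1}$. Also, the derivatives of order $l$ of $a_k\widetilde W_k(\cdot/\lambda_k)$ are at most $C_la_ke^{2\nu_k}\lambda_k^{-l}$ on $B_{2R_k}$. All these bounds are $O(e^{-q\ell_k^2})$ for every $q$, so \eqref{eq:weight} gives (c).

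For (d), we have $Z=0$ where $h=H_k$. On the two interpolation shells, write $h(\lambda_ky)=a_k(W_k(y)+\mathsf r(y))$. By \eqref{eq:in}, by \eqref{eq:out} with $k+1$ in place of $k$, and by interior estimates for harmonic functions,
\[
|D^l\mathsf r|\leq C_lG_{k+1}^{-1/2}e^{y_3}.
\]
Since $G_{k+1}=e^{\ell_k^3}$, it follows from \eqref{eq:W} that $D^2h\neq0$ on these shells, and that
\[
|D^l_yZ|\leq C_lG_{k+1}^{-1/2}\eps_k^{-1-l}\leq C_l\eps_k .
\]
Together with \eqref{eq:Z}, this shows $|D_x^lZ|\leq C_l\eps_k\lambda_k^{-l}$ on $\{\lambda_k\leq|x|\leq2R_k\}$. By \eqref{eq:weight}, $Z$ is negligible.
\end{proof}

\section{The sheets and the necks}\label{s:sheets}

From now on we work in a neighbourhood of the origin, which we shrink finitely many times without comment. Whenever $p$ and $k$ appear together, $p\in X_k$. Let
\[
\Ncal_p=p+\Ncal(\tau_k,c_p),
\]
and let $\alpha_p$ and $\delta_p$ be the corresponding numbers from Lemma \ref{lem:neck}. The $\delta_p$ are negligible, so in particular $\delta_p\ll\tau_k$. Moreover $c\tau_k\leq|\alpha_p|\leq C\tau_k^{1/2}$, and $\alpha_p$ and $c_p$ have opposite signs. We write the end of $\Ncal_p$ over $\pi_0$ as $\{\xi=n_p(x)\}$.

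\subsection{The two sheets near $\pi_0$}
The matrix $\widetilde S=(I-Z)D^2h$ is symmetric and trace free. Let $\mathsf t(s)=s^{-1}\tan s$, and set $\Lambda=\mathsf t(\widetilde S)(I-Z)$. Then $\Lambda-I$ is negligible on $\Dcal$. The graph of $\Lambda D^2h=\tan\widetilde S$ is $e^{i\widetilde S}\pi_0$, and $e^{i\widetilde S}\in SU(3)$. Hence
\begin{equation}\label{eq:Lambda}
\Ecal_0(\Lambda D^2h)=0 .
\end{equation}

Near $p$, one sheet will be exactly the neck, which accounts for the pole of $h$. The regular part $h_p$ is carried, with the opposite sign, by the other sheet. The function $\hat h(y)=\tau_k^{-2}h_p(p+\tau_ky)$ is harmonic on $B_4$ and bounded by $\varrho=b_kR_k^{-25}\tau_k^{-2}$. The contraction principle in $C^{2,1/2}(\overline B_3)$ gives a solution of
\[
\Delta\varphi=\det(D^2\varphi-D^2\hat h),\qquad\varphi|_{\partial B_3}=0,
\]
of norm at most $C\varrho^3$. Interior Schauder estimates, applied first to $\varphi-\hat h$ and then to $\varphi$, give $\|\varphi\|_{C^l(B_2)}\leq C_l\varrho^3$. Define $v_p(p+\tau_ky)=\tau_k^2(\varphi-\hat h)(y)$. Then the graph of $\nabla v_p$ is special Lagrangian, and $b_k^{-1}(v_p+h_p)$ is negligible on the balls $B_{2\tau_k}(p)$.

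With $\chi_p(x)=\chi((x-p)/\tau_k)$, let
\[
u_1=\sum_p\chi_p\nabla v_p,\qquad u_2=\sum_p\chi_pn_p+\Big(1-\sum_p\chi_p\Big)\Lambda\nabla h,\qquad w=u_2-u_1 .
\]
The map $u_1$ is negligible on a punctured ball, and so is smooth across $0$. The map $u_2$ is negligible on $\Dcal$. By Lemma \ref{lem:neck} and Proposition \ref{prop:h}(a),(b), on the annuli $\{\tau_k/2<|x-p|\leq3\tau_k\}$,
\begin{equation}\label{eq:w}
b_k^{-1}(w-\nabla h)\text{ is negligible},\qquad b_k^{-1}w\text{ is moderate},\qquad|w|\geq b_k .
\end{equation}
For the last inequality, note that the pole contributes at least $b_k/(36\tau_k^2)$ to $|\nabla h|$, whereas $|\nabla h_p|\leq Cb_kR_k^{-25}\tau_k^{-1}$.

\subsection{The sheet near $\Pi_0$}
We use the coordinates $\zeta=(iz_1,-iz_2,z_3)$, in which $\phi_0$ and $g_0$ keep their form. Thus
\[
y:=\mathrm{Re}\,\zeta=(-\xi_1,\xi_2,x_3),\qquad\mathrm{Im}\,\zeta=(x_1,-x_2,\xi_3).
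\]
The graph of a map $u(y)$ means the set $\{\mathrm{Im}\,\zeta=u(y)\}$.

Let $\hat\chi_p(t)=\chi((t-p_3)/R_k^{13})$. These functions have disjoint supports. Let $\varsigma(t)\in\{\pm1\}$ equal $1$ outside the sets $\{50R_k\leq|t|\leq2/G_k\}$, and change sign exactly at the heights $p_3$. Define
\begin{align*}
\gamma(t)&=\sum_p\hat\chi_p(t)\tan(\alpha_p)(t-p_3)+\Big(1-\sum_p\hat\chi_p(t)\Big)\varsigma(t)\theta(t),\\
f_0(y)&=\int_0^{y_3}\gamma(t)\,dt+\sum_p\hat\chi_p(y_3)\Big(p_1y_1-p_2y_2-\tfrac12\tan(\alpha_p/2)|y'|^2\Big).
\end{align*}
The sign pattern in Proposition \ref{prop:h}(a) ensures that $\varsigma$ exists, and that it has the sign of $\tan(\alpha_p)(t-p_3)$ on the support of $\hat\chi_p$. Since $|\alpha_p|\geq c\tau_k$, \eqref{eq:weight} yields
\begin{equation}\label{eq:gamma}
|\gamma(t)|\geq\theta(t)\qquad\text{if }|t-p_3|\geq\tau_k/4\text{ for all }p .
\end{equation}

On the support of $\hat\chi_p$, the quantities $|p'|$, $|\alpha_p|$ and $\theta(t)$ are at most $C\tau_k^{1/2}$, which is $O(R_k^q)$ for every $q$. Hence $f_0$ is smooth and vanishes to infinite order on $\{y_3=0\}$. Over the slab $\{|y_3-p_3|<R_k^{13}\}$, the graph of $\nabla f_0$ is the special Lagrangian plane $p+\Pi_{\alpha_p}$.

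Let $f$ be given by Lemma \ref{lem:borel} with $\mathcal G=\tr-\det$. Then $f=f_0$ on the slabs, and $\Ecal_0(D^2f)$ vanishes to infinite order on $\{y_1=0\}$. Also $\nabla f(0)=0$ and $D^2f(0)=0$.

Put $\bar p=(0,0,p_3)$. Let $\Dcal'$ be a small punctured ball about $y=0$ with all the balls $\overline B_{\tau_k/2}(\bar p)$ removed. Over $\{\tau_k/4\leq|y-\bar p|\leq3\tau_k\}$, the second end of $\Ncal_p$ is the graph of a map $n_p'$, and $n_p'-\nabla f$ is negligible by Lemma \ref{lem:neck}. On $\Dcal'$ define
\[
u_3=\nabla f+\sum_p\chi\big((y-\bar p)/\tau_k\big)\,(n_p'-\nabla f).
\]

\begin{lemma}\label{lem:sep}
In a punctured neighbourhood of the origin, $|\xi|<\theta(x)^2$ on the graphs of $u_1$ and $u_2$, and $|\xi|>4\theta(x)^2$ on the graph of $u_3$.
\end{lemma}

\begin{proof}
The first claim holds because $u_1$ and $u_2$ are negligible. Take a point of the graph of $u_3$, and let $t=y_3=x_3$. We may assume that $|D^2f|\leq\frac1{10}$. We may also assume that $|u_3-\nabla f|\leq\frac1{10}\theta(t)$, since $|y|\leq2|t|$ on the support of this difference. As $\nabla f=\nabla f_0$ on the axis and $|y'|=|\xi'|$, we obtain
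\[
|\xi_3-\gamma(t)|\leq\tfrac1{10}\big(|\xi'|+\theta(t)\big),\qquad|x'|\leq\tfrac1{10}\big(|\xi'|+|t|\big).
\]
If $|\xi'|<\theta(t)$, then $y\in\Dcal'$ and \eqref{eq:weight} show that \eqref{eq:gamma} applies, so $|\xi_3|\geq\theta(t)/2$. Thus $|\xi|\geq\theta(t)/2$ in all cases.

Suppose that $|\xi|\leq4\theta(x)^2$. Then $x\neq0$, since $y\neq0$, and the bound on $x'$ gives $|x|\leq2|t|$. So $|\xi|\geq\theta(x/2)/2>4\theta(x)^2$ for small $x$, which is a contradiction.
\end{proof}

Let $L$ be the graph of $u_1$. The \emph{core} of $\Ncal_p$ is what remains after removing its first end over $\{|x-p|>\tau_k/2\}$ and its second end over $\{|y-\bar p|>\tau_k/2\}$. It is a compact subset of $\Bbf_{\tau_k}(p)$. Let $M$ be the union of the graph of $u_2$, the graph of $u_3$ and all the cores.

By construction $M=\Ncal_p$ in $\Bbf_{\tau_k}(p)$, and the two graphs are disjoint by Lemma \ref{lem:sep}. Hence $M$ is a smooth, properly embedded submanifold of a punctured ball.

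\section{The calibration}\label{s:cal}

A \emph{correction} is a pair $(\beta,K)$, consisting of a $2$-form and an $\mathfrak{so}(3)$-valued function, with $d\beta$ and $K$ small. By Lemma \ref{lem:alg}(a), the closed form $\phi_0+d\beta$ is a calibration for the metric $g(\phi_0+d\beta,K)$. We say that the correction \emph{calibrates} a submanifold if this form does.

\subsection{One sheet}
By Lemma \ref{lem:alg}(c),(d) and the implicit function theorem, there are smooth functions $\mathsf s(S)$ and $\mathsf K(S)$ of a small matrix $S$ such that
\begin{equation}\label{eq:one}
\Ecal\Big(\phi_0+\mathsf s(S)\bigwedge_{j=1}^3\big(d\xi_j-(S\,dx)_j\big),\ \mathsf K(S),\ S\Big)=0,\qquad|\mathsf s(S)|+|\mathsf K(S)|\leq C|\Ecal_0(S)| .
\end{equation}
Given a map $u$ with small derivative, let $\eta=\xi-u(x)$ and
\[
\beta_u=\mathsf s(Du)\,\eta_1\,d\eta_2\wedge d\eta_3,\qquad K_u=\mathsf K(Du).
\]
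At points of the graph of $u$ we have $d\beta_u=\mathsf s(Du)\,d\eta_1\wedge d\eta_2\wedge d\eta_3$. So $(\beta_u,K_u)$ calibrates this graph. It vanishes over any open set on which the graph is already special Lagrangian.

We apply this to $u_1$, and write $(\beta_1,K_1)$ for the result and $\phi_1=\phi_0+d\beta_1$. This correction is negligible, and is supported over the annuli $\{\tau_k\leq|x-p|\leq2\tau_k\}$.

\subsection{The second sheet}
The graph of $u_2$ crosses $L$, so it cannot be corrected independently of $L$. We use the fact that its remaining error
\[
\mathsf e(x)=\Ecal\big(\phi_1(x,u_2(x)),\,K_1(x),\,Du_2(x)\big)
\]
is a combination of the components of $w$.

\begin{lemma}\label{lem:ideal}
On $\Dcal$ we have $\mathsf e=\sum_{j=1}^3w_j\mathsf e_j$, where the $\mathsf e_j$ are negligible and vanish for $|x-p|\leq\tau_k$.
\end{lemma}

\begin{proof}
Outside the balls $B_{2\tau_k}(p)$ we have $w=u_2=\Lambda\nabla h$ and $\mathsf e=\Ecal_0(Du_2)$. Substituting $\nabla h=\Lambda^{-1}w$ in the term where $\Lambda$ is differentiated, we get
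\[
Du_2=\Lambda D^2h+\sum_jw_jS_j
\]
with negligible matrices $S_j$. By \eqref{eq:Lambda}, we may take
\[
\mathsf e_j=\int_0^1D\Ecal_0\Big(\Lambda D^2h+t\sum_iw_iS_i\Big)[S_j]\,dt .
\]

Now consider the annuli $\{\tau_k/2<|x-p|\leq3\tau_k\}$. Subtract from $\mathsf e$ the same expression with $u_1$ in place of $u_2$, which is zero. Since $\phi_1-\phi_0$, $K_1$, $u_1$ and $u_2$ are negligible, the fundamental theorem of calculus gives
\[
\mathsf e=D\Ecal_0(0)[Dw]+A_1[w]+A_2[Dw],
\]
where $A_1$ and $A_2$ are negligible fields of linear maps. Here $h$ is harmonic, so $D\Ecal_0(0)[D^2h]=0$. By \eqref{eq:w}, $b_k^{-1}\mathsf e$ is negligible, and hence so is $\mathsf e_j:=w_j\mathsf e/|w|^2$. For $|x-p|\leq\tau_k$ we have $u_2=n_p$, $\phi_1=\phi_0$ and $K_1=0$, so $\mathsf e=0$ there.

Finally, we join the two choices of $\mathsf e_j$ with a cutoff on $\{2\tau_k\leq|x-p|\leq3\tau_k\}$. These cutoffs are moderate.
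\end{proof}

Let $\eta=\xi-u_1(x)$ and $\tilde\eta=\xi-u_2(x)$, and read indices modulo $3$. For functions $\mu_j(x)\in\R$ and $\widehat K_j(x)\in\mathfrak{so}(3)$ to be chosen, set
\[
\beta_2=\sum_j\mu_j\,\eta_j\,\tilde\eta_{j+1}\,d\eta_{j+2}\wedge d\eta_j,\qquad K_2=\sum_j\eta_j\widehat K_j .
\]
Then
\[
d\beta_2=\sum_j\eta_j\,d(\mu_j\tilde\eta_{j+1})\wedge d\eta_{j+2}\wedge d\eta_j .
\]
So $d\beta_2$ and $K_2$ vanish at every point of $L$. At points of the graph of $u_2$,
\[
d\beta_2=\sum_jw_j\mu_j\Psi_j,\qquad K_2=\sum_jw_j\widehat K_j,\qquad\text{where }\Psi_j=d\tilde\eta_{j+1}\wedge d\eta_{j+2}\wedge d\eta_j .
\]
By Lemma \ref{lem:ideal}, the correction $(\beta_1+\beta_2,K_1+K_2)$ therefore calibrates both graphs, provided that for $j=1,2,3$,
\begin{equation}\label{eq:system}
\mathsf e_j+\int_0^1D_{(\phi,K)}\Ecal\Big(\phi_1+t\sum_iw_i\mu_i\Psi_i,\ K_1+t\sum_iw_i\widehat K_i,\ Du_2\Big)\big[\mu_j\Psi_j,\widehat K_j\big]\,dt=0 .
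\end{equation}
Here $\phi_1$ is evaluated at $(x,u_2(x))$. Indeed, multiplying \eqref{eq:system} by $w_j$ and summing gives $\Ecal(\phi_1+d\beta_2,K_1+K_2,Du_2)=0$.

For each $x$, \eqref{eq:system} is a system of twelve equations in the twelve unknowns $(\mu_j,\widehat K_j)$, and it involves none of their derivatives. It depends smoothly on the parameters
\[
\mathsf e_j,\quad w,\quad Du_1,\quad Du_2,\quad\phi_1-\phi_0,\quad K_1,
\]
all of which are negligible. When the parameters vanish, the system reads
\[
D_{(\phi,K)}\Ecal(\phi_0,0,0)[\mu_j\,d\xi_{123},\widehat K_j]=0,\qquad j=1,2,3,
\]
which is an invertible linear system by Lemma \ref{lem:alg}(d). The implicit function theorem gives a solution which is a smooth function of the parameters and is zero when all the $\mathsf e_j$ are zero. Hence $(\beta_2,K_2)$ is negligible, and it extends by zero over the balls $B_{\tau_k}(p)$.

\subsection{The third sheet}
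Let $(\beta_3,K_3)$ be the one-sheet correction of $u_3$, formed in the coordinates $\zeta$. It vanishes for $\tau_k/2<|y-\bar p|\leq\tau_k$, and we extend it by zero over $B_{\tau_k}(\bar p)$. It is the sum of two terms. The first is the correction of $\nabla f$, which is smooth, is zero over the slabs, and by \eqref{eq:one} vanishes to infinite order on $\{\xi_1=0\}$. The second is supported over the annuli $\{\tau_k\leq|y-\bar p|\leq2\tau_k\}$, and is negligible for the weight $\theta(y)$.

So $(\beta_3,K_3)$ is smooth near $0$. On the set $\{|\xi|\leq4\theta(x)^2\}$ we have $|\xi_1|\leq4\theta(x)^2$ and $|y|\leq2|x|$. Hence on that set all its derivatives are $O(\theta(x)^q)$ for every $q$.

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:3d}]
The cutoffs $\chi_1=\chi(\xi/\theta(x)^2)$ and $\chi_2=\chi(\xi/(2\theta(x)^2))$ are moderate. We set them equal to $0$ on $\{x=0\}$. By the preceding estimates, the corrections
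\[
(\beta,K)=\chi(z/r)\,\chi_1\cdot(\beta_1+\beta_2,\,K_1+K_2),\qquad(\beta',K')=\chi(z/r)\,(1-\chi_2)\cdot(\beta_3,K_3)
\]
are smooth on $\C^3$ for small $r$, and vanish to infinite order at $0$. They tend to zero in every $C^l$ norm as $r\downarrow0$. The pair $(d\beta,K)$ vanishes where $|\xi|\geq2\theta(x)^2$, and $(d\beta',K')$ vanishes where $|\xi|\leq2\theta(x)^2$. Define
\[
\phi=\phi_0+d\beta+d\beta',\qquad g=g(\phi_0+d\beta,K)+g'(\phi_0+d\beta',K')-g_0,
\]
where $g'$ is the map of Lemma \ref{lem:alg} in the coordinates $\zeta$. At each point at most one of the two corrections contributes, so $(\phi,g)$ is a linear pull-back of $(\phi_0,g_0)$.

By Lemma \ref{lem:sep}, in $\Bbf_r\setminus\{0\}$ we have $\chi_1=\chi_2=1$ near the graphs of $u_1$ and $u_2$, and $\chi_1=\chi_2=0$ near the graph of $u_3$. So all three graphs are calibrated. In the balls $\Bbf_{\tau_k}(p)$ all corrections vanish, so the cores are calibrated as well.

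To prove (a), note that the maps $u_2,u_3$ are $o(|x|)$ and $o(|y|)$ respectively, and that their derivatives tend to $0$ at the origin. Since $\Ncal_p$ has density $2$ at infinity, the monotonicity formula bounds the measure of its core by $C\tau_k^3$. So the cores and the removed balls of generation $k$ have total measure $O(R_k^{-12}\tau_k^3)=o(R_k^3)$, and they lie outside the ball of radius $R_k$. Each of the two graphs therefore contributes $1$ to the density of $M$ at $0$, and the cores contribute nothing.

Finally, on $B_{R_k}\setminus B_{2\lambda_k}$ we have $u_1=0$ and $u_2=\Lambda\nabla h$, with $\Lambda$ invertible. Thus $u_2$ vanishes exactly where $\nabla h$ does, and $Du_2=\Lambda D^2h$ at those points. Parts (b) and (c) now follow from Proposition \ref{prop:h}(e).
\end{proof}

\section{Proof of the results in Section \ref{s:prelim}}\label{s:proofs}

\begin{proof}[Proof of Lemma \ref{lem:charges}]
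Let $\mathcal Q=[-\tau,\tau]^2\times[-\sigma,\sigma]$, and let $\mathcal P$ be the space of polynomials on $\R^3$ of degree less than $J$, with the norm $\|f\|=\max_{\mathcal Q}|f|$. Markov's inequality gives
\[
\|\partial_1f\|,\ \|\partial_2f\|\leq J^2\tau^{-1}\|f\|,\qquad\|\partial_3f\|\leq J^2\sigma^{-1}\|f\| .
\]

Expand $U_i=\sum_{j\leq d_i}|x|^{-j-1}Y_{i,j}(x/|x|)$ in spherical harmonics. Write $f_{\leq d}$ for the Taylor polynomial of degree $d$ of $f$ at $0$, and define
\[
\mathcal L(f)=\sum_{i=1}^2\frac1{4\pi}\int_{\partial B_1}f_{\leq d_i}\sum_{j\leq d_i}(2j+1)Y_{i,j}\,d\Hcal^2,\qquad f\in\mathcal P .
\]
On $\partial B_1$ we have $|f_{\leq d}|\leq e^3(J^2/\tau)^d\|f\|$. By Cauchy--Schwarz and orthogonality,
\[
\|\mathcal L\|\leq\sum_ie^3(2d_i+1)(J^2/\tau)^{d_i}\max_{\partial B_1}|U_i|\leq b/8 .
\]
Let $f_x\in\mathcal P$ be the Taylor polynomial of degree $J-1$ of $p\mapsto|x-p|^{-1}$. The Legendre expansion of this kernel shows that $\mathcal L(f_x)=U_1(x)+U_2(x)$ for $x\neq0$. It also shows that
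\begin{equation}\label{eq:tail}
\big||x-p|^{-1}-f_x(p)\big|\leq2^{1-J}|x|^{-1}\qquad\text{for }p\in\mathcal Q,\ |x|\geq4\sigma .
\end{equation}

Let $I=12J^2$, and divide each side of $\mathcal Q$ into $I$ equal parts. Choose one point in each of the $I^3$ cells, in such a way that the heights are the numbers $-\sigma+2\sigma i/I^3$, $0\leq i<I^3$. Call this set $X'$. By Markov's inequality, $f\in\mathcal P$ oscillates by at most $\frac12\|f\|$ on each cell, so $\|f\|\leq2\max_{X'}|f|$. By the Hahn--Banach theorem, $\mathcal L$ is represented by charges on $X'$ of total variation at most $b/4$.

For each $p\in X'$ and $0\leq i\leq J$, now add the charge $(-1)^ib$, halved if $i\in\{0,J\}$, at the point
\[
p+\frac{\sigma}{2I^3}\Big(1-\cos\frac{i\pi}J\Big)e_3 .
\]
By the discrete orthogonality of the Chebyshev polynomials, the added charges annihilate $\mathcal P$. Let $X\supset X'$ be the set of all these points, and let $c_p$ be the total charges. Their sizes lie in $[b/4,b]$, and their signs are as claimed because $J$ is odd. The heights are at least $\sigma I^{-3}\sin^2(\pi/2J)\geq\sigma/(12^3J^8)$ apart. Since $\sum c_pf_x(p)=U_1(x)+U_2(x)$, the estimate follows from \eqref{eq:tail}.
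\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:borel}]
The expression $\mathcal G(D^2f)$ is affine in $\partial_{11}f$. The coefficient is $1$ or $1-\partial_{22}f\,\partial_{33}f+(\partial_{23}f)^2$, and on $\{y_1=0\}$ it is determined by $f_0$ and is not zero. So the equation $\mathcal G(D^2f)=0$ recursively determines a unique formal solution
\[
f_0+\sum_{j\geq2}F_j(y_2,y_3)\,y_1^j
\]
with smooth coefficients. By uniqueness, $F_j=0$ on every set $V'$ as in the statement. As in Borel's lemma, take
\[
f=f_0+\sum_{j\geq2}F_j\,y_1^j\,\chi(y_1/s_j),
\]
where $s_j\downarrow0$ so fast that the series converges in $C^\infty_{\mathrm{loc}}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:neck}]
We recall Lawlor's construction \cite{La}, in the form given in \cite[Section 3.3]{IJO}. For $\kappa_1,\kappa_2,\kappa_3>0$, let
\[
\mathsf P(s)=\frac{\prod_j(1+\kappa_js^2)-1}{s^2},\qquad\psi_j(t)=\int_{-\infty}^t\frac{\kappa_j\,ds}{(1+\kappa_js^2)\sqrt{\mathsf P(s)}} .
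\]
Then $\sum_j\psi_j(\infty)=\pi$, and the points
\[
z_j=e^{i\psi_j(t)}\sqrt{\kappa_j^{-1}+t^2}\ \omega_j,\qquad t\in\R,\ \omega\in\partial B_1,
\]
form a properly embedded special Lagrangian $\Ncal$.

Take $(\kappa_1,\kappa_2,\kappa_3)=(1,1,\kappa)$, so that $\mathsf P(s)=2+\kappa+(1+2\kappa)s^2+\kappa s^4$, and let $\alpha(\kappa)=\psi_3(\infty)$. The bound $\mathsf P\geq2$ gives $\alpha(\kappa)\leq C\sqrt\kappa$, and integrating over $[-1,1]$ gives $\alpha(\kappa)\geq c\kappa$. Since $\psi_j(-t)=\psi_j(\infty)-\psi_j(t)$, the isometry $z_j\mapsto e^{i\psi_j(\infty)}\bar z_j$ exchanges the two ends of $\Ncal$. It maps $\pi_0$ to $\Pi_{\alpha(\kappa)}$, so it suffices to study the end $t\to-\infty$.

For $t=-\rho/\sqrt\kappa$, a change of variables gives
\[
\psi_j=\int_\rho^\infty\frac{\kappa\,ds}{(s^2+\kappa/\kappa_j)\sqrt{s^4+(1+2\kappa)s^2+\kappa(2+\kappa)}}=\frac\kappa{3\rho^3}\big(1+O(\rho^{-2})\big).
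\]
The corresponding point of $\sqrt\kappa\,\Ncal$ has $x_j=\rho\,\omega_j(1+O(\rho^{-2}))$ and $\xi_j=x_j\tan\psi_j$. The error terms are smooth functions of $\rho^{-2}$ near $0$, uniformly in $\kappa\in(0,1]$. So this end of $\sqrt\kappa\,\Ncal$ is a graph over $\{|x|\geq C\}$ of the form
\[
\xi=\frac\kappa3\,\frac x{|x|^3}+O(\kappa|x|^{-4}),
\]
with the corresponding bounds on all derivatives. The rest of $\sqrt\kappa\,\Ncal$, apart from its two ends, lies in $\Bbf_{2C}$. For $c_0<0$ we take $\Ncal(\kappa,c_0)=\delta\sqrt\kappa\,\Ncal$, noting that $\kappa\delta^3/3=|c_0|$. For $c_0>0$ we take its complex conjugate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:alg}]
The $GL(6,\R)$-orbit of $\phi_0$ is open, and its stabilizer has Lie algebra $\mathfrak{sl}(3,\C)$ \cite[Section 2]{Hi}. So there is a smooth map $\phi\mapsto\mathsf A(\phi)\in GL(6,\R)$, defined near $\phi_0$, with $\mathsf A(\phi_0)=I$ and $\mathsf A(\phi)^*\phi_0=\phi$. For $K\in\mathfrak{so}(3)$ we have $e^{iK}\in SL(3,\C)$. Hence $A=e^{iK}\mathsf A(\phi)$ also pulls $\phi_0$ back to $\phi$. Let
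\[
g(\phi,K)=A^*g_0,\qquad\Ecal(\phi,K,S)=\Ecal_0(S'),
\]
where $S'$ is the matrix whose graph is the image under $A$ of the graph of $S$. Then (a), (b) and (c) hold.

For (d), the derivative in the direction $K$ is $(0,2K)$. It remains to show that the derivative in $s$ has a nonzero first component. This component is the trace of the block of $\dot{\mathsf A}=D\mathsf A(\phi_0)[d\xi_{123}]$ that maps $x$ to $\xi$. Let
\[
\Psi=d\xi_1\wedge dx_2\wedge dx_3+dx_1\wedge d\xi_2\wedge dx_3+dx_1\wedge dx_2\wedge d\xi_3 .
\]
The Lie derivatives of $\phi_0$ along the linear fields $E_1(x,\xi)=(0,x)$ and $E_2(x,\xi)=(\xi,0)$ are $-2\Psi$ and $\Psi-3\,d\xi_{123}$. Therefore
\[
\dot{\mathsf A}\in-\tfrac16(E_1+2E_2)+\mathfrak{sl}(3,\C).
\]
For elements of $\mathfrak{sl}(3,\C)$ the block in question is trace free. So the first component equals $-\frac12$.
\end{proof}

\end{document}
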